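\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\eps}{\epsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tran}{{\mathrm T}}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\tr}{tr}

\title{The Hardness of Beating Random Projections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask how much an efficient algorithm can gain over a random projection by looking at the data. A Gaussian map into $O(\eps^{-2}\log n)$ dimensions preserves the lengths of any $n$ vectors up to a factor $1+\eps$. A particular dataset may admit a far better projection, and many practical methods for Nearest Neighbor Search (NNS) try to find one. We prove that, unless $\mathrm{NP}=\mathrm{RP}$, no polynomial-time algorithm can find a linear map with distortion $1+\eps$ and dimension $c\,\eps^{-2}\log n$, \emph{even if a projection onto a single line preserves every length exactly}. Here $c>0$ is a universal constant. Thus ignoring the data is an optimal approximation algorithm for linear dimension reduction, up to a constant factor. The result extends to large distortion and to maps that may distort a fraction of the vectors. For NNS it also extends to encoders computed by small ReLU networks of constant depth.
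\end{abstract}

\section{Introduction}

The Johnson--Lindenstrauss Lemma \cite{JL84} reduces the dimension of $n$ vectors to $O(\eps^{-2}\log n)$ while changing their lengths by a factor of at most $1+\eps$. The map is a random matrix, drawn before the vectors are seen. It is one of the main tools for high-dimensional Nearest Neighbor Search (NNS) \cite{IM98}: one projects the dataset, searches the low-dimensional image, and checks the candidates that turn up.

Practitioners often prefer to fit the projection to the dataset. PCA trees \cite{Spr91}, spectral hashing \cite{WTF08} and neural encoders \cite{SH09} all do so, and other methods directly minimize the dimension of a near-isometric linear map \cite{HSYB15,GHI13}. Abdullah, Andoni, Kannan and Krauthgamer \cite{AAKK14} put the underlying question to theory: can the projection be optimized for the given dataset, and does this beat a random choice? They gave a positive answer in a semi-random model, where data in a hidden low-dimensional subspace is perturbed by large Gaussian noise. For worst-case data they pointed to the lower bounds showing that random projections are optimal \cite{Alo03,JW13,AIP06}.

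Those lower bounds do not answer the question. They exhibit inputs, or input distributions, on which \emph{no} projection is good. A data-aware algorithm is meant for the other inputs, on which a good projection exists and only has to be found. For all the lower bounds say, a polynomial-time algorithm might come within a constant factor of the best dimension on every dataset.

In this work we show that the opposite extreme holds. On some datasets the best dimension is one, and yet no efficient algorithm can improve on a random projection by more than a constant factor.

\subsection{Hardness Results}

We describe the results informally here. The precise statements are Theorems~\ref{thm:main} and~\ref{thm:nns}. Throughout, $c$ and $C$ are positive universal constants, and hardness is NP-hardness under randomized polynomial-time reductions.

Our first result concerns a list of $n$ unit vectors, with the promise that some linear functional takes the value $\pm1$ on all of them. A Gaussian map achieves distortion $D$ in dimension $O(\log n/\kappa(D))$, where
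\begin{equation}\label{eq:kappa}
\kappa(D)=\ln\bigl(1+(D-1)^2\bigr).
\end{equation}
This is $O(\eps^{-2}\log n)$ for $D=1+\eps\le2$, and $O(\log n/\log D)$ for $D\ge 2$. We show that it is hard to find a linear map with distortion $D$ and dimension $c\log n/\kappa(D)$, for every $D$ between $1+1/\mathrm{polylog}(n)$ and $\mathrm{polylog}(n)$. In this range, the best polynomial-time approximation ratio for the minimum dimension is therefore $\Theta(\log n/\kappa(D))$.

The difficulty is not confined to a few exceptional vectors. A Gaussian map into $\R^k$ distorts an $e^{-\Omega(\kappa(D)k)}$ fraction of the vectors. For fixed $D$, we show that an efficient algorithm cannot guarantee a fraction below $e^{-O(\kappa(D)k)}$, for any $k$ up to $c\log n/\kappa(D)$. The result also holds for the pairwise distances of a point set (Corollary~\ref{cor:main}). Stated for the matrix $A^\tran A$ of the map $A$, it shows that the rank $O(\eps^{-2}\log n)$ given by randomized rank reduction for semidefinite programs \cite{SYZ08} is the best obtainable in polynomial time, even when an exact rank-one solution exists.

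Our second result is about NNS itself. We are given the dataset and even the queries in advance, and each query has a nearest neighbor that is closer than all other points by a factor $D$. Some projection onto a line preserves all the nearest neighbors, so binary search would answer every query. Nevertheless, it is hard to find a map into $c\log n/\kappa(D)$ dimensions that leaves fewer than $n^{1/5}$ false candidates per query. This remains true if the map may be a ReLU network with $L=O(1)$ hidden layers of width $n^{1/(8L)}$. A random projection into $C\log n/\kappa(D)$ dimensions leaves no false candidates.

We do not determine the optimal constant $c$, and we do not rule out arbitrary nonlinear maps.

\subsection{Related Work}

The dimension in the Johnson--Lindenstrauss Lemma is now well understood as an extremal quantity \cite{Alo03,LN16,LN17,Jai26}, as is the failure probability of oblivious maps \cite{JW13,KMN11}. The closest of these works to ours is the lower bound of Larsen and Nelson for linear maps \cite{LN16}. Their hard set consists mainly of polynomially many random vectors. We borrow that idea, together with the standard inequality between the trace, rank and Frobenius norm of a matrix. Our sets must in addition be computationally indistinguishable from sets with a perfect one-dimensional projection.

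On the algorithmic side, Hegde et al.\ \cite{HSYB15} search for a low-dimensional near-isometry by trace minimization. Grant, Hegde and Indyk \cite{GHI13} approximate the best orthogonal projection in time exponential in the target dimension. Kannan, Shin and Woodruff \cite{KSW26} extend the semi-random analysis of \cite{AAKK14} to larger Gaussian noise, and Khanna, Padaki and Waingarten \cite{KPW26} study the learning of partition trees for NNS. Our instances with a perfect projection consist of a one-dimensional signal plus large \emph{adversarial} noise. They show that an assumption on the noise, such as the Gaussian one in \cite{AAKK14,KSW26}, is needed for finding the projection.

Several neighboring problems are known to be hard. These include exact realization of a weighted graph in a fixed dimension \cite{Sax79}, approximating the least distortion of a general metric in a fixed dimension \cite{MS10}, fitting a subspace to points \cite{VVYZ07}, and low-rank matrix completion with relaxed rank and accuracy \cite{HMRW14,CH25}. They are different problems, and their hardness is incomparable with ours. For the dimension of a linear embedding with constant distortion, we are not aware of any earlier hardness factor that grows with $n$.

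Our reduction starts from Label Cover with polylogarithmically small soundness \cite{MR10,DS14}. Encoding a label by a coordinate, and decoding from large coefficients, is standard in hardness results for halfspaces and subspaces \cite{KS11,FGRW12,GRSW16}. Our vectors make an independent random choice among neighboring vertices for each label, which resembles the test of Feldman et al.\ \cite{FGRW12}.

\subsection{Techniques and Ideas}

We first describe the natural attempt and why it fails. Take a Label Cover instance, and give each pair (vertex, label) its own coordinate. For each vertex, include all sign vectors on its coordinates. A labeling defines a functional that is $\pm1$ on all of these. Conversely, a map into $\R^k$ sends each coordinate to a vector, and if it preserves the lengths of all signed sums, then some of these vectors must be long. We would like to decode a labeling from such \emph{heavy} labels.

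The first obstacle is size. An alphabet $\Sigma$ produces $2^{|\Sigma|}$ sign vectors, so we can only afford $|\Sigma|=O(\log n)$. The soundness of Label Cover is then too weak to decode from lists of size $\mathrm{poly}(k)$. We instead use a polynomially large alphabet and keep only a random sample of the vectors. Every linear map behaves on the sample as it does on the whole distribution, up to an error $n^{-1/3}$. Hence it suffices to show that a map without heavy labels fails with probability $e^{-O(\kappa(D)k)}$ or more, which is the very quantity that governs random projections.

The second obstacle is consistency between vertices. The usual remedy imposes linear equations along the edges. But heavy labels can cancel in these equations, and preventing this calls for a \emph{smooth} Label Cover instance. We do not know how to obtain the smoothness we would need at polynomial size.

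We therefore impose no equations at all, and let each vector describe a decision tree of depth two. The tree reads the label $a$ of a vertex $u$, then reads the label of a random neighbor \emph{chosen independently for each $a$}, and outputs a random sign. A satisfying labeling reaches exactly one leaf. Now suppose the instance is far from satisfiable. A map may still have heavy labels at every vertex, but they are inconsistent, so each one is selected only rarely. The image of a random vector is then a sum of independent symmetric terms, all of very small variance.

Such a sum need not be close to Gaussian, since it can have rare large jumps. Our analytic tool, Theorem~\ref{thm:sum}, says that this does not help: up to a constant factor in the exponent, the length of the sum is no better concentrated than that of a Gaussian vector in the same dimension.

\section{The Model}\label{sec:model}

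The input is a list $T=(t_1,\ldots,t_n)$ of unit vectors in $\Q^d$, with repetitions allowed. For a linear map $A:\R^d\to\R^k$ and $D>1$, define
\[
\err_D(A,T)=\min_{\alpha>0}\ \frac1n\,\bigl|\{i:\ \norm{At_i}\notin[\alpha,D\alpha]\}\bigr| .
\]
We say that $A$ has \emph{distortion} at most $D$ on $T$ if $\err_D(A,T)=0$. A \emph{perfect projection} for $T$ is a vector $y\in\R^d$ with $|\ip{y}{t_i}|=1$ for all $i$. It is a scaled orthogonal projection onto a line, and it has distortion $1$.

Given $D$, we always write $\eps=\min\{D-1,1\}$, and $\kappa(D)$ is as in \eqref{eq:kappa}. We will use that $\kappa(D)\ge\eps^2\ln2$, that $e^{\kappa(D)}\ge D^2/2$, and that $\kappa(D^2)=\Theta(\kappa(D))$. We say it is \emph{hard} to distinguish two cases if a randomized polynomial-time algorithm for doing so would imply $\mathrm{NP}\subseteq\mathrm{BPP}$, or equivalently $\mathrm{NP}=\mathrm{RP}$. All statements are for sufficiently large inputs.

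\subsection{Preliminary Observations}

We begin with the standard guarantee that our lower bound matches.

\begin{lemma}\label{lem:gauss}
Let $G$ be a $k\times d$ matrix of independent standard Gaussians. For every $T$ and $D>1$ we have $\E\err_D(G,T)\le2e^{-c\kappa(D)k}$. In particular, $G$ has distortion at most $D$ with high probability once $k\ge C\ln n/\kappa(D)$.
\end{lemma}
\begin{proof}
Each $\norm{Gt_i}^2$ has the $\chi^2_k$ distribution. By the Chernoff bound, it lies outside $[k/D,kD]$ with probability at most $e^{-kI(D)}+e^{-kI(1/D)}$, where $I(x)=(x-1-\ln x)/2$. The ratios $I(D)/\kappa(D)$ and $I(1/D)/\kappa(D)$ are positive and continuous, and they stay away from $0$ as $D\to1$ and as $D\to\infty$.
\end{proof}

A \emph{Label Cover} instance consists of a bipartite multigraph $(U,W,E)$ without isolated vertices, a label set $\Sigma$ for the vertices of $U$, a label set $\Sigma_w$ for each $w\in W$, and a map $\pi_e:\Sigma_w\to\Sigma$ for each edge $e=(u,w)$. A labeling $(a_u),(b_w)$ satisfies $e$ if $\pi_e(b_w)=a_u$. The \emph{value} is the largest fraction of edges that a labeling satisfies. The \emph{size} $N$ is the length of the description, with all maps given as tables, so $\sum_w|\Sigma_w|\le N$.

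\begin{theorem}[Dinur and Steurer \cite{DS14}, building on \cite{MR10}]\label{thm:lc}
For every constant $\beta>0$, it is NP-hard to distinguish Label Cover instances of size $N$ and value $1$ from those of value at most $(\ln N)^{-\beta}$.
\end{theorem}

The next lemma supplies the weights that will give all our vectors the same length.

\begin{lemma}\label{lem:lp}
In polynomial time we can either certify that an instance has value less than $1$, or delete some labels from the sets $\Sigma_w$ so that the following hold.
\begin{enumerate}
\item[(a)] Every labeling that satisfies all edges survives.
\item[(b)] Parallel edges carry the same map, which we denote $\pi_{uw}$.
\item[(c)] We have rational probability vectors $\mu_u$ on $\Sigma$ and $\mu_w$ on $\Sigma_w$, with all $\mu_w(b)>0$, such that $\sum_{b\in\pi_{uw}^{-1}(a)}\mu_w(b)=\mu_u(a)$ for every edge $(u,w)$ and every $a\in\Sigma$.
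\end{enumerate}
\end{lemma}
\begin{proof}
Consider the linear program asking for probability vectors that satisfy the equations in (c) on every edge, with $\mu_w(b)=0$ whenever two parallel edges at $w$ disagree on $b$. A labeling that satisfies all edges gives a feasible solution. So if the program is infeasible, the value is less than $1$. Otherwise, maximize each variable in turn, and average the solutions to get one of maximal support. Delete the labels $b$ with $\mu_w(b)=0$.
\end{proof}

Deleting labels cannot increase the value.

\section{Warmup: Spectral Truncation under Small Adversarial Noise}\label{sec:warmup}

We first record a case in which a good projection \emph{can} be found, since it shows what hard instances must look like. Suppose $A$ is $\Lambda$ times the orthogonal projection onto a $k$-dimensional subspace, and $\norm{At_i}\approx1$ for all $i$. Then $\Lambda t_i$ is a signal of length about $1$ in the subspace, plus orthogonal noise of length at most $\Lambda$. The following is a simple analysis of the trace heuristic of \cite{HSYB15}, and we claim no novelty for it.

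\begin{proposition}\label{prop:warm}
Suppose some $A:\R^d\to\R^k$ has spectral norm at most $\Lambda$ and satisfies $1\le\norm{At_i}\le D$ for all $i$. For $0<\eta<1$, one semidefinite program and one eigendecomposition yield a map $A'$ into dimension at most $k\Lambda^2/\eta$ with $1-\eta\le\norm{A't_i}^2\le D^2$ for all $i$.
\end{proposition}
\begin{proof}
Minimize $\tr X$ over $X\succeq0$ subject to $1\le t_i^\tran Xt_i\le D^2$. The matrix $A^\tran A$ is feasible, so $\tr X\le k\Lambda^2$. Let $X'$ keep only the eigenvalues of $X$ above $\eta$. Then $X'$ has rank at most $k\Lambda^2/\eta$, and $0\preceq X-X'\preceq\eta I$. Factor $X'=A'^\tran A'$.
\end{proof}

Thus in any hard instance the noise must be much longer than the signal. This is also the regime of main interest in \cite{AAKK14}.

\section{Fluctuations of a Sum of Small Vectors}\label{sec:sum}

Before giving the reduction, we isolate its analytic core. A random vector $Z$ is \emph{symmetric} if $Z$ and $-Z$ have the same distribution. We show that a sum of independent symmetric vectors in $\R^k$, each of very small variance, cannot stay in a thin shell much more reliably than a Gaussian vector does.

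\subsection{Truncation and Scalar Sums}

We use the following form of the inequalities of L\'evy and Hoffmann-J{\o}rgensen. A proof is in Appendix~\ref{app:levy}.

\begin{fact}\label{fact:levy}
Let $Z_1,\ldots,Z_m$ be independent symmetric random vectors with sum $S$, and suppose $\Pr[\norm S>t]\le\rho\le10^{-3}$. Let $Z_j'=Z_j\mathbf 1[\norm{Z_j}\le t]$ and $S'=\sum_jZ_j'$. Then:
\begin{enumerate}
\item[(a)] $\Pr[S'\ne S]\le2\rho$ and $\sum_j\Pr[\norm{Z_j}>t]\le4\rho$.
\item[(b)] $\Pr[\norm{\sum_{j\in J}Z'_j}>t]\le6\rho$ for every set $J$ of indices.
\item[(c)] $\Pr[\norm{S'}>2it]\le(6\rho)^i$ for every integer $i\ge0$.
\item[(d)] $\sum_j\E\min\{\norm{Z_j}^2,t^2\}\le5t^2$ and $\E\norm{S'}^4\le18t^4$.
\end{enumerate}
\end{fact}

A Gaussian that exceeds $t$ with probability $e^{-p}$ has variance about $t^2/p$. The next lemma gives the same upper bound for sums of small terms.

\begin{lemma}\label{lem:scalar}
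Let $X_1,\ldots,X_m$ be independent symmetric real random variables with $\Pr[|\sum_jX_j|>t]\le\rho\le10^{-3}$, and put $p=\ln(1/\rho)$. If $|X_j|\le b$ and $\E X_j^2\le t^2/p^2$ for all $j$, then
\[
\sum_j\E X_j^2\le\frac{64t^2}{p}+4\rho b^2 .
\]
\end{lemma}
\begin{proof}
Truncate at $t$ as in Fact~\ref{fact:levy}, and let $v_j=\E X_j'^2$ and $\lambda=p/(4t)$. By part (c),
\[
\E e^{\lambda S'}\le\sum_{i\ge0}e^{2(i+1)t\lambda}(6\rho)^i=\frac{e^{p/2}}{1-6\sqrt\rho}\le e^p .
\]
On the other hand $\lambda^2v_j\le1$, so by symmetry
\[
\E e^{\lambda S'}=\prod_j\E\cosh(\lambda X_j')\ge\prod_j\Bigl(1+\frac{\lambda^2v_j}2\Bigr)\ge\exp\Bigl(\frac{\lambda^2}4\sum_jv_j\Bigr).
\]
Hence $\sum_jv_j\le4p/\lambda^2=64t^2/p$. By part (a), the truncation removed at most $4\rho b^2$.
\end{proof}

\subsection{Vector Sums}

\begin{theorem}\label{thm:sum}
Let $D>1$, $0<\rho\le10^{-6}\eps^{10}$ and $p=\ln(1/\rho)$. Let $Z_1,\ldots,Z_m$ be independent symmetric random vectors in $\R^k$ with
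\[
\E\min\{\norm{Z_j}^2,D^2\}\le\tau:=\frac{\eps^2}{160kp^2}\qquad\text{for all }j .
\]
If $\Pr\bigl[\norm{\sum_jZ_j}\notin[1,D]\bigr]\le\rho$, then $k\ge c\,p/\kappa(D)$.
\end{theorem}
\begin{proof}
Truncate at $t=D$ as in Fact~\ref{fact:levy}. Let $K_j=\E Z_j'Z_j'^\tran$ and $K=\sum_jK_j$, so that $K$ is the covariance of $S'$. Then
\begin{equation}\label{eq:basic}
\Pr[\norm{S'}\notin[1,D]]\le3\rho,\qquad\tr K_j\le\tau,\qquad\tfrac12\le\tr K\le5D^2 .
\end{equation}

\emph{Case 1: $D\ge2$.} We show that $S'$ is short too often. Let $g\sim N(0,2pI_k)$. Then
\[
\E e^{-p\norm{S'}^2}=\E_g\,\phi(g),\qquad\text{where }\phi(g)=\prod_j\E_{Z'_j}\cos\ip{g}{Z_j'} .
\]
If $\norm g^2\le1/\tau$, then each $x_j=g^\tran K_jg$ is at most $1$. The $j$-th factor is then at least $1-x_j/2\ge e^{-x_j}$, so $\phi(g)\ge e^{-g^\tran Kg}$. For all other $g$ we use $\phi(g)\ge-1\ge e^{-g^\tran Kg}-2$. Since $1/(2p\tau)\ge2k+3p$, the bound $\Pr[\chi^2_k\ge k+2\sqrt{kp}+2p]\le e^{-p}$ of \cite{LM00} gives $\Pr[\norm g^2>1/\tau]\le\rho$. Using the AM--GM inequality,
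\[
\E e^{-p\norm{S'}^2}\ge\det(I+4pK)^{-1/2}-2\rho\ge\Bigl(1+\frac{20pD^2}k\Bigr)^{-k/2}-2\rho .
\]
By \eqref{eq:basic}, the left side is at most $3\rho+e^{-p}=4\rho$. Therefore $\frac k2\ln(1+20pD^2/k)\ge p-\ln6\ge p/2$. For $x=p/k$ this gives
\[
x\le\ln(1+20D^2x)\le\ln(20D^2)+\ln(1+x)\le\ln(20D^2)+\tfrac x2+\tfrac15 .
\]
Hence $p/k=O(\ln D)=O(\kappa(D))$.

\emph{Case 2: $D=1+\eps<2$.} We split $S'$ into two independent halves, and bound their inner product from below and from above. In the Frobenius inner product, $\norm K_F^2\ge(\tr K)^2/k\ge1/(4k)$, while $\sum_j\norm{K_j}_F^2\le\tau\tr K\le20\tau\le1/(8k)$. For a uniformly random set $J$ of indices,
\[
\E_J\Bigl\langle\sum_{j\in J}K_j,\sum_{j\notin J}K_j\Bigr\rangle=\frac14\Bigl(\norm K_F^2-\sum_j\norm{K_j}_F^2\Bigr)\ge\frac1{32k}.
\]
Fix a set $J$ attaining this bound. Let $S_1=\sum_{j\in J}Z_j'$ and $S_2=\sum_{j\notin J}Z_j'$. By independence,
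\begin{equation}\label{eq:lower}
\E\ip{S_1}{S_2}^2\ge\frac1{32k}.
\end{equation}

The vectors $S_1+S_2$ and $S_1-S_2$ have the same distribution. So with probability at least $1-6\rho$ both have length in $[1,D]$, and then $|\ip{S_1}{S_2}|\le(D^2-1)/4\le\eps$. Call $s\in\R^k$ \emph{regular} if $\norm s\le2$ and $\Pr[|\ip s{S_2}|>\eps]\le\sqrt\rho$. By Markov's inequality and Fact~\ref{fact:levy}(b), $S_1$ fails to be regular with probability at most $6\sqrt\rho+6\rho\le7\sqrt\rho$.

For regular $s$, the variables $X_j=\ip s{Z_j'}$ with $j\notin J$ satisfy $|X_j|\le4$ and $\E X_j^2\le4\tau\le\eps^2/(p/2)^2$. Lemma~\ref{lem:scalar}, with $t=\eps$ and failure probability $\sqrt\rho$, gives
\[
\E\ip s{S_2}^2\le128\eps^2/p+64\sqrt\rho .
\]
For other $s$ we use $\E\ip s{S_2}^2\le\norm s^2\tr K\le20\norm s^2$. By Jensen's inequality and Fact~\ref{fact:levy}(d), $\E\norm{S_1}^4\le\E\norm{S'}^4=O(1)$. So by Cauchy--Schwarz, these values of $S_1$ contribute $O(\rho^{1/4})$. Combining with \eqref{eq:lower},
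\[
\frac1{32k}\le\frac{128\eps^2}p+O(\rho^{1/4})=O\Bigl(\frac{\eps^2}p\Bigr),
\]
where the last step uses $p\rho^{1/4}=O(\rho^{1/5})=O(\eps^2)$. Hence $k=\Omega(p/\eps^2)=\Omega(p/\kappa(D))$.
\end{proof}

\section{Hardness of Finding a Good Projection}\label{sec:main}

We now prove our main result.

\begin{theorem}\label{thm:main}
There is a universal constant $C$ such that the following holds for all constants $B\ge1$ and $\gamma>0$. Given a list $T$ of $n$ unit vectors in $\Q^d$ with $d\le n^\gamma$, it is hard to distinguish between:
\begin{enumerate}
\item[] \textsc{Yes}: $T$ has a perfect projection.
\item[] \textsc{No}: For every $k\ge1$, every linear $A:\R^d\to\R^k$, and every $D\in[1+\ln^{-B}n,\ \ln^Bn]$,
\[
\err_D(A,T)\ \ge\ (\eps/2)^C\,e^{-C\kappa(D)k}-n^{-1/3}.
\]
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
There is a universal $c>0$ such that the following hold for $D$ in the above range.
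\begin{enumerate}
\item[(a)] In the \textsc{No} case, $k\le c\ln n/\kappa(D)$ implies $\err_D(A,T)\ge n^{-1/4}$.
\item[(b)] Unless $\mathrm{NP}=\mathrm{RP}$, no randomized polynomial-time algorithm, given $D$ and a list with a perfect projection, finds a linear map with distortion $D$ and dimension at most $c\ln n/\kappa(D)$.
\item[(c)] The same holds for the pairwise distances of $2n$ points, under the promise that some projection onto a line preserves them with distortion $1+O(1/n)$.
\end{enumerate}
\end{corollary}
\begin{proof}
For (a), take $c=1/(10C)$ and note that $(\eps/2)^C=n^{-o(1)}$. Part (b) follows, since a proposed map can be checked. For (c), use the points $int_1$ and $int_1+t_i$ for $i=1,\ldots,n$. Their differences include all of $T$. A perfect projection preserves the distance within each pair exactly. Points with indices $i\ne j$ are at distance $|i-j|n\pm2$ both before and after this projection.
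\end{proof}

\subsection{Reduction Description}

We start from an instance of Theorem~\ref{thm:lc} with $\beta=16B+9$, and apply Lemma~\ref{lem:lp}. If the lemma certifies that the value is less than $1$, we have already decided the instance.

Otherwise, choose pairwise orthogonal rational vectors $e_{w,b}$, for $w\in W$ and $b\in\Sigma_w$, with $\norm{e_{w,b}}^2=\mu_w(b)$. To construct them, write $\mu_w(b)=x/z=xz/z^2$ with integers $x,z$. Expand $xz$ in binary, write each power of two as one or two squares, and use a private coordinate for each square. The ambient dimension $d$ is polynomial in $N$, and the vectors span a subspace of dimension at most $N$.

For $u\in U$, a \emph{random neighbor} is the other endpoint of a uniformly random edge at $u$. A \emph{selector} at $u$ is a function $s$ from $\Sigma$ to the neighbors of $u$. Given a selector and signs $\sigma_{a,b}\in\{\pm1\}$, define
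\begin{equation}\label{eq:test}
t(u,s,\sigma)=\sum_{a\in\Sigma}\ \sum_{b\in\pi_{u,s(a)}^{-1}(a)}\sigma_{a,b}\;e_{s(a),b}.
\end{equation}
Let $\mathcal T$ be the distribution of the following vector.
\begin{enumerate}
\item Choose a uniformly random edge $(u,w)$, and independent uniform signs $\sigma$.
\item With probability $1/2$, set $s(a)=w$ for all $a$. We call this the \emph{constant test} at $w$.
\item Otherwise, let each $s(a)$ be an independent random neighbor of $u$. We call this the \emph{mixed test} at $u$.
\item Output $t(u,s,\sigma)$.
\end{enumerate}
The list $T$ consists of $n=N^\ell$ independent samples from $\mathcal T$. Here $\ell\ge7$ is an integer constant large enough that $d\le n^\gamma$.

\subsection{Analysis}

We first check that the vectors have unit length, and that a satisfying labeling gives a perfect projection. We then bound the failure probability of an arbitrary map on the distribution $\mathcal T$. Finally, we pass from $\mathcal T$ to the sample $T$.

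\subsubsection{Analysis: Completeness}

\begin{claim}\label{cl:complete}
Every vector \eqref{eq:test} has unit length. If the instance has value $1$, then these vectors have a common perfect projection.
\end{claim}
\begin{proof}
A vector $e_{w,b}$ can occur in \eqref{eq:test} only in the term $a=\pi_{uw}(b)$, so it occurs at most once. By Lemma~\ref{lem:lp}(c), the squared length is $\sum_a\mu_u(a)=1$.

Let $(a_u),(b_w)$ satisfy all edges, and put $y=\sum_we_{w,b_w}/\mu_w(b_w)$. Then $\ip y{e_{w,b}}$ is $1$ if $b=b_w$, and $0$ otherwise. The inner sum for $a$ contains the label $b_{s(a)}$ exactly when $a=\pi_{u,s(a)}(b_{s(a)})$, that is, when $a=a_u$. So exactly one term of \eqref{eq:test} contributes to $\ip y{t(u,s,\sigma)}$, and it contributes $\pm1$.
\end{proof}

\subsubsection{Analysis: Soundness}

\begin{lemma}\label{lem:sound}
There is a universal constant $C_1$ with the following property. Let $D>1$ and $1/n\le\rho\le(\eps/2D)^{C_1}$, and suppose the instance has value $\delta\le10^{-7}\bigl(\eps/(D\ln n)\bigr)^8$. If a linear map $A:\R^d\to\R^k$ satisfies
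\[
\Pr_{t\sim\mathcal T}\bigl[\norm{At}\notin[1,D]\bigr]\le\rho,
\]
then $k\ge\ln(1/\rho)/(C_1\kappa(D))$.
\end{lemma}
\begin{proof}
We say that a test \emph{fails} if $\norm{At}\notin[1,D]$. Put
\[
p=\ln\frac1{16\rho},\qquad\tau=\frac{\eps^2}{160kp^2},\qquad M=\frac{5D^2}\tau .
\]
For $C_1$ large we have $\frac12\ln(1/\rho)\le p\le\ln n$. If $k>p/\eps^2$ we are done, because $\kappa(D)\ge\eps^2\ln2$. So assume $k\le p/\eps^2$, which gives $M\le800D^2p^3/\eps^4$. By the bound on $\delta$, and by the bound on $\rho$ for $C_1$ large,
\begin{equation}\label{eq:params}
\delta<\frac1{8M^2},\qquad8000\rho\le\frac1{4M},\qquad16\rho\le10^{-6}\eps^{10}.
\end{equation}
For the middle inequality, note that $\rho p^3=O(\sqrt\rho)$.

\emph{Step 1: most vertices have few heavy labels.} Write $v_{w,b}=Ae_{w,b}$, and call $b$ \emph{heavy} at $w$ if $\norm{v_{w,b}}^2>\tau$. Call $w$ \emph{good} if its constant test fails with probability at most $10^{-3}$, and \emph{bad} otherwise. The constant tests fail with average probability at most $2\rho$. So the endpoint $w$ of a random edge is bad with probability at most $2000\rho$.

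The constant test at $w$ is mapped to $\sum_b\pm v_{w,b}$ with independent signs. If $w$ is good, Fact~\ref{fact:levy}(d) gives $\sum_b\min\{\norm{v_{w,b}}^2,D^2\}\le5D^2$. Hence a good vertex has at most $M$ heavy labels.

\emph{Step 2: at some vertex $u$, the heavy labels do not agree.} Call $a\in\Sigma$ \emph{popular} at $u$ if, with probability more than $1/(4M)$, a random neighbor $w$ of $u$ is good and has a heavy label in $\pi_{uw}^{-1}(a)$. Let $\theta$ be the probability that the endpoint $u$ of a random edge has a popular label.

Label each such $u$ by a popular label, and each good $w$ by a uniformly random heavy label if it has one. Label all other vertices arbitrarily. In expectation this satisfies at least a $\theta\cdot\frac1{4M}\cdot\frac1M$ fraction of the edges. By \eqref{eq:params}, $\theta<1/2$.

By Markov's inequality, each of (ii) and (iii) below is violated by the endpoint $u$ of a random edge with probability at most $1/4$. We may therefore fix a vertex $u$ such that:
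\begin{enumerate}
\item[(i)] no label is popular at $u$;
\item[(ii)] a random neighbor of $u$ is bad with probability at most $8000\rho$;
\item[(iii)] the mixed test at $u$ fails with probability at most $8\rho$.
\end{enumerate}

\emph{Step 3: the mixed test at $u$ is a sum of small vectors.} Its image under $A$ is $\sum_aY_a$, where
\[
Y_a=\sum_{b\in\pi_{u,s(a)}^{-1}(a)}\sigma_{a,b}\,v_{s(a),b}.
\]
The vectors $Y_a$ are independent and symmetric. Call $a$ \emph{large} if $\E\min\{\norm{Y_a}^2,D^2\}>\tau$. By (iii) and Fact~\ref{fact:levy}(d), at most $M$ labels are large.

Let $\mathcal E$ be the event that, for every large $a$, the neighbor $s(a)$ has no heavy label in $\pi_{u,s(a)}^{-1}(a)$. By (i), (ii) and \eqref{eq:params},
\[
\Pr[\mathcal E]\ge1-M\Bigl(\frac1{4M}+8000\rho\Bigr)\ge\frac12 .
\]
The event $\mathcal E$ depends only on the values $s(a)$ for large $a$. So we can fix these values such that $\mathcal E$ holds and the test fails with conditional probability at most $16\rho$.

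After this conditioning, the image is a sum of independent symmetric vectors of two kinds: the vectors $Y_a$ for $a$ not large, and the individual terms $\sigma_{a,b}v_{s(a),b}$ for $a$ large. Each such vector $Z$ satisfies $\E\min\{\norm Z^2,D^2\}\le\tau$. For the first kind this holds by definition, and for the second by $\mathcal E$. Theorem~\ref{thm:sum}, with failure probability $16\rho$, now gives $k\ge cp/\kappa(D)$.
\end{proof}

\subsubsection{Analysis: Sampling}

\begin{claim}\label{cl:sample}
With probability $1-o(1)$ over $T$, the following holds simultaneously for all $k$, all linear $A:\R^d\to\R^k$ and all $D>1$:
\[
\frac1n\bigl|\{i:\norm{At_i}\notin[1,D]\}\bigr|\ \ge\ \Pr_{t\sim\mathcal T}\bigl[\norm{At}\notin[1,D]\bigr]-n^{-1/3}.
\]
\end{claim}
\begin{proof}
All the vectors lie in a subspace of dimension at most $N$. As a condition on $tt^\tran$, the event $\norm{At}\notin[1,D]$ is a union of two halfspaces in dimension at most $N^2$. These events thus form a class of VC dimension $O(N^2)$. For a class of VC dimension $V$, the expected maximum deviation between empirical frequencies and probabilities is $O(\sqrt{V/n})$ \cite[Section~8.3]{Ver18}. Since $n\ge N^7$, this is $O(n^{-5/14})=o(n^{-1/3})$. Apply Markov's inequality.
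\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The reduction runs in polynomial time. By Claim~\ref{cl:complete}, an instance of value $1$ always yields the \textsc{Yes} case. Suppose instead that the value is at most $(\ln N)^{-16B-9}$. Since $\ln n=\ell\ln N$, the hypothesis on $\delta$ in Lemma~\ref{lem:sound} holds for every $D$ in the stated range.

Let $C=2C_1$. Given $A$ and $D$, put $\rho=(\eps/2)^Ce^{-C\kappa(D)k}$. If $\rho<1/n$ there is nothing to prove. Otherwise, $e^{\kappa(D)}\ge D/2$ and $\eps\le1$ imply $\rho\le(\eps/2D)^{C_1}$. Moreover, $\ln(1/\rho)>C_1\kappa(D)k$. By Lemma~\ref{lem:sound}, every rescaling $A/\alpha$ fails on $\mathcal T$ with probability more than $\rho$. By Claim~\ref{cl:sample}, the \textsc{No} case holds with probability $1-o(1)$.
\end{proof}

\section{Nearest Neighbor Search}\label{sec:nns}

We now turn to our second result. An \emph{NNS instance with gap $D$} is a list $P$ of $n$ data points and a set $Q$ of at most $n$ queries. Each query $q$ has a data point $p^*$ at distance $1$, and all other data points are at distance at least $D$ from $q$. Given a map $F:\R^d\to\R^k$, a \emph{false candidate} for $q$ is a data point $p$ other than $p^*$ with
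\[
\norm{F(p)-F(q)}\le\norm{F(p^*)-F(q)} .
\]
A search that inspects the points in order of their distance in the image may have to inspect every false candidate. By Lemma~\ref{lem:gauss} with distortion $\sqrt D$, a Gaussian map into $O(\ln n/\kappa(D))$ dimensions has no false candidates, with high probability.

A \emph{ReLU network} with $L$ hidden layers of width $h$ is a composition of $L+1$ affine maps, with $x\mapsto\max\{x,0\}$ applied coordinatewise between them, in which all intermediate dimensions are at most $h$. We place no bound on its weights.

\begin{theorem}\label{thm:nns}
There is a universal $c>0$ such that the following holds for all constants $B,L\ge1$, and every rational $D=D(n)\in[1+\ln^{-B}n,\ \ln^Bn]$ computable in time $\mathrm{poly}(n)$. Given an NNS instance with gap $D$, it is hard to distinguish between:
\begin{enumerate}
\item[] \textsc{Yes}: Some linear map into $\R$ has no false candidates for any query.
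\item[] \textsc{No}: Let $k\le c\ln n/\kappa(D)$, and let $F:\R^d\to\R^k$ be linear, or a ReLU network with $L$ hidden layers of width at most $n^{1/(8L)}$. Then $F$ has at least $n^{1/5}$ false candidates per query on average.
\end{enumerate}
\end{theorem}

\subsection{Reduction Description}

The idea is to place many tiny copies of a hard list along a curve in general position. A small network must be affine on long runs of consecutive copies.

Let $T=(t_1,\ldots,t_m)$ be an input of Theorem~\ref{thm:main}, with parameters $2B+1$ and $\gamma=1/(8L)$. A perfect projection solves a linear system $\ip y{t_i}=\pm1$. So by Cramer's rule we can compute an integer $\Lambda\ge1$ of polynomial bit length such that, if $T$ has a perfect projection, it has one with $\norm y\le\Lambda$. Define
\[
R=m^2,\qquad\eta=\frac1{4Rd\Lambda},\qquad r=\frac\eta{d\,(2R)^{d+2}},\qquad z(x)=x\,t_1+\eta\,(x^2,x^3,\ldots,x^{d+1}).
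\]
The queries are $q_i=z(i/R)$ for $i=1,\ldots,R$. Around $q_i$ we place $m+1$ data points:
\[
p_i^*=q_i+(r/D)\,t_{i\bmod m},\qquad\text{and}\qquad q_i+r\,t_j\quad(j=1,\ldots,m),
\]
where $i\bmod m$ is taken in $\{1,\ldots,m\}$. Thus $n=m^2(m+1)$, and all coordinates have polynomial bit length. We finally scale everything by $D/r$, which plays no role in the analysis.

\subsection{Analysis: Completeness}

The second term of $z(x)$ has length at most $\eta\sqrt d$ for $x\in[0,1]$. So distinct queries are at distance at least $1/R-2\eta\sqrt d\ge1/(2R)\ge2r$. Hence $q_i$ is at distance $r/D$ from $p_i^*$ and at least $r$ from every other data point, and the instance has gap $D$.

Let $y$ be a perfect projection with $\norm y\le\Lambda$. It preserves the distance from each query to its own $m+1$ points. It also keeps distinct queries at distance at least $1/R-2\eta\sqrt d\Lambda\ge1/(2R)\ge2r$. So it has no false candidates.

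\subsection{Analysis: Affine Pieces}

Let $\mathcal B_i$ be the closed ball of radius $r$ around $q_i$.

\begin{claim}\label{cl:curve}
Let $f$ be a nonconstant affine function on $\R^d$. Then $f(z(x))$ has at most $d+1$ roots, and $f$ has a zero in at most $d+1$ of the balls $\mathcal B_i$.
\end{claim}
\begin{proof}
Let $\xi\ne0$ be the gradient of $f$. The polynomial $f(z(x))$ has degree at most $d+1$. Its coefficients of $x^2,\ldots,x^{d+1}$ form the vector $\eta\xi$, so one of them has absolute value at least $\eta\norm\xi/d$. In particular, the polynomial is nonzero.

If $f$ has a zero in $\mathcal B_i$, then $|f(z(i/R))|\le r\norm\xi$. Suppose this happens for $d+2$ indices. The Lagrange basis polynomials for these nodes have coefficients of absolute value at most $(2R)^{d+1}$. So every coefficient of $f(z(x))$ has absolute value at most $(d+2)(2R)^{d+1}r\norm\xi<\eta\norm\xi/d$, a contradiction.
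\end{proof}

\begin{claim}\label{cl:pieces}
Let $F$ be a ReLU network with $L$ hidden layers of width $h$. Then $\{1,\ldots,R\}$ can be partitioned into at most $(7hd)^L$ intervals with the following property. For each interval $J$ with $|J|>1$, the map $F$ agrees with a single affine map on $\bigcup_{i\in J}\mathcal B_i$.
\end{claim}
\begin{proof}
We use induction on the layers. Consider an interval on whose balls the earlier layers agree with one affine map. On these balls, each unit of the next layer receives an affine function $f$. For each nonconstant $f$, cut the interval at the roots of $f(z(x))$, and on both sides of every index whose ball contains a zero of $f$. By Claim~\ref{cl:curve}, this creates at most $3h(d+1)+1\le7hd$ subintervals. On the balls of a subinterval with more than one element, every $f$ has constant sign. So the new layer is affine there.
\end{proof}

\subsection{Analysis: False Candidates}

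Suppose $T$ is in the \textsc{No} case, and let $F$ be as in Theorem~\ref{thm:nns}. Divide the indices into $m$ blocks of $m$ consecutive indices. We have $(7hd)^L\le7^Ln^{1/8}m^{1/8}=O(\sqrt m)$. So by Claim~\ref{cl:pieces}, there are at least $m/2$ blocks on whose balls $F$ is a single affine map. This is trivially so if $F$ is linear.

Fix such a block, and let $A$ be the linear part of that affine map. Each $t_i$ is the direction of the nearest neighbor for exactly one query in the block. So the block has a false candidate for every pair $(i,j)$ with
\begin{equation}\label{eq:inv}
D\norm{At_j}\le\norm{At_i}.
\end{equation}
The distortion $D^2$ lies in the range of Theorem~\ref{thm:main} for $m$ vectors and parameter $2B+1$. Also $\kappa(D^2)=O(\kappa(D))$ and $\ln n=O(\ln m)$. So if $c$ is small enough, Corollary~\ref{cor:main}(a) gives $\err_{D^2}(A,T)\ge m^{-1/4}$.

Let $\alpha$ be a median of the lengths $\norm{At_i}$. If $\alpha=0$, then \eqref{eq:inv} holds for at least $m^2/2$ pairs. Otherwise, at least $m^{3/4}$ of the lengths lie outside $[\alpha/D,\alpha D]$. Each of them satisfies \eqref{eq:inv} together with each of the $m/2$ or more lengths on the other side of the median. A pair is counted at most twice, so the block has at least $m^{7/4}/4$ false candidates.

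Summing over the blocks and dividing by the $m^2$ queries gives an average of at least $m^{3/4}/8\ge n^{1/5}$. This proves Theorem~\ref{thm:nns}.\hfill$\square$

\appendix

\section{Short Review of Sums of Symmetric Random Vectors}\label{app:levy}

L\'evy's inequalities \cite[Proposition~2.3]{LT91} state that, for independent symmetric random vectors $Z_1,\ldots,Z_m$ with sum $S$,
\[
\Pr\Bigl[\max_j\norm{Z_j}>t\Bigr]\le2\Pr[\norm S>t]
\qquad\text{and}\qquad
\Pr\Bigl[\max_l\Bigl\|\sum_{j\le l}Z_j\Bigr\|>t\Bigr]\le2\Pr[\norm S>t].
\]
The rest of Fact~\ref{fact:levy} follows from the stopping-time argument of Hoffmann-J{\o}rgensen (see \cite[Chapter~6]{LT91}), which we recall.

\begin{proof}[Proof of Fact~\ref{fact:levy}]
The first inequality gives $\Pr[S'\ne S]\le2\rho$, and also $\prod_j(1-\Pr[\norm{Z_j}>t])\ge1-2\rho$. Hence $\sum_j\Pr[\norm{Z_j}>t]\le-\ln(1-2\rho)\le4\rho$. This proves (a).

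It follows that $\Pr[\norm{S'}>t]\le3\rho$. The $Z_j'$ are independent and symmetric. So by the second inequality, for any ordering of them, the probability that some partial sum has norm more than $t$ is at most $6\rho$. This proves (b).

For (c), add the $Z_j'$ one at a time, and \emph{restart} whenever the sum accumulated since the last restart has norm more than $t$. At that moment its norm is at most $2t$. Given the past, the probability of another restart is at most $6\rho$, by the previous paragraph with the remaining vectors ordered first. If $i\ge1$ and there are fewer than $i$ restarts, then $\norm{S'}\le2(i-1)t+t<2it$. This proves (c).

Finally, (c) gives $\E\norm{S'}^q\le\sum_{i\ge0}(2(i+1)t)^q(6\rho)^i$. For $\rho\le10^{-3}$, this is at most $4.2\,t^2$ when $q=2$, and at most $18\,t^4$ when $q=4$. By (a), $\sum_j\E\min\{\norm{Z_j}^2,t^2\}\le\E\norm{S'}^2+4\rho t^2\le5t^2$. This proves (d).
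\end{proof}

\end{document}
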